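\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbf E}
\newcommand{\HH}{\mathbf H}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title[Wires of Wigner matrices]{Ohm's law, conductance fluctuations and
localization length for wires of Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

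\begin{abstract}
We prove the main predictions of the Dorokhov--Mello--Pereyra--Kumar (DMPK)
theory of disordered wires for the one-dimensional block Anderson model, at any
fixed disorder strength and any bulk energy. The blocks are $N\times N$ Wigner
matrices with vanishing third moments, and their entries may be discrete. We
obtain Ohm's law with an error of essentially order one, the DMPK law for the
transmission eigenvalues, and Gaussian conductance fluctuations with the
universal variance $2/(15\beta)$. We also determine the localization length
including its constant. The proofs rest on a resolvent law that is uniform in
the rank of the observable.
\end{abstract}

\maketitle

\section{Introduction}

A disordered wire with $N$ channels is modelled by the operator
\begin{equation}\label{H}
 (H\psi)_n=\psi_{n-1}+\psi_{n+1}+\lambda W_n\psi_n,\qquad \psi_n\in\mathbf C^N,
\end{equation}
where $\lambda>0$ and the $W_n$ are independent real symmetric ($\beta=1$) or
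complex Hermitian ($\beta=2$) Wigner matrices. This \emph{block Anderson model}
goes back to Wegner \cite{Weg}. It is a random Schr\"odinger operator on a
strip, and also a random band matrix of band width $N$. A piece of length $L$
between two leads has transmission eigenvalues $T_1,\dots,T_N\in(0,1]$, and
their sum $g$ is its \emph{conductance}.

Physics gives a detailed picture of such wires in terms of a single material
constant, the resistivity $\varrho$; see the review \cite{Bee}. For
$1\ll L\ll N$ one expects \emph{Ohm's law}
\begin{equation}\label{ohm0}
 g\approx \frac{N}{\varrho L}.
\end{equation}
Although $g$ is large in this regime, its variance should be the universal
number $2/(15\beta)$ \cite{Alt,LS,MS}. For $L\gg N$ the conductance should
decay exponentially \cite{Tho,EL,Dor}, the smallest Lyapunov exponents being
\begin{equation}\label{lyap0}
 \gamma_j\approx\frac{\varrho}{N}\Bigl(j-1+\frac1\beta\Bigr).
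\end{equation}
In particular, the \emph{localization length} $1/\gamma_1$ should double when
time reversal symmetry is broken. All these predictions follow from the
\emph{DMPK equation} \cite{Dor,MPK}, which describes the $T_i$ as a diffusion
with time $\varrho L/N$. That equation is derived by postulating that each
slice of the wire scatters weakly and isotropically. Neither postulate holds
for \eqref{H}.

Rigorous derivations of this picture have treated the limit in which the
disorder tends to zero first, at fixed $N$. In that limit Bachmann, Butz and De
Roeck \cite{BD,BBD} connected microscopic wires with the DMPK theory and Ohm's
law; see also Valk\'o and Vir\'ag \cite{VV}. The Lyapunov exponents of Wegner's
model were computed to order $\lambda^2$ by Sadel and Schulz-Baldes \cite{SS},
see also \cite{RS}. At fixed disorder most work has concerned the order of the
localization length of band matrices. The upper bounds in
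\cite{Sch,PSSS,CS,CPSS} were improved by Drogin \cite{Dro} to the optimal order
of $N^2$ sites, i.e.\ $N$ blocks, for entries with regular densities.
Delocalization on shorter scales was proved by Yau and Yin \cite{YY}, for
general entries by Erd\H os and Riabov \cite{ER}, and for the Gaussian block
Anderson model by Truong, Yang and Yin \cite{TYY}. To our knowledge, neither
the constant in the localization length nor the law of the conductance had been
found at fixed disorder, even for Gaussian blocks.

In this paper we prove \eqref{ohm0}, \eqref{lyap0} and the DMPK law for every
fixed $\lambda$ and every bulk energy, with an explicit $\varrho$
(Theorems~\ref{thm:ohm}, \ref{thm:dmpk} and \ref{thm:lyap}). The universal
fluctuations follow for $N^{1-\delta}\le L\ll N$ (Corollary~\ref{cor:ucf}). At
the band centre, for example, we obtain for all $\lambda>0$ that
\[
 \frac1{\gamma_1}=(1+o(1))\,\frac{4\beta N}{\lambda^2}.
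\]

We end with a description of the method. The guiding idea is taken from the
\emph{rank-uniform local law} of Cipolloni, Erd\H os and Schr\"oder \cite{CES}
(see also \cite{CEH}): the fluctuation of a resolvent tested against an
observable is governed by the Hilbert--Schmidt norm of the observable. We build
the wire one block at a time. If $t$ is the transmission matrix of the first
$n$ blocks, then the new conductance is $\Tr tt^*Q$, where $Q$ is made of two
resolvents of the next block. The observable $tt^*$ has effective rank $N/n$,
so every rank between $N$ and one occurs along the wire. With the operator norm
the errors would add up to $\sqrt L$, and with the isotropic law to
$\sqrt{N/L}$. With the Hilbert--Schmidt norm they add up to order one. We
cannot quote the theorem of \cite{CES}, because the preceding blocks deform our
Wigner matrix by an arbitrary non-normal matrix. We prove the version we need
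in Proposition~\ref{prop:law}. It is much simpler than \cite{CES}, since our
spectral parameters stay away from the real axis.

Two further steps are needed. First, the blocks not yet revealed are replaced by
a scalar \emph{effective medium}, which is readjusted after each step. This
removes the leading drift of $Q$. The medium is the coherent potential of
\cite{Sov,Weg}, and its role resembles that of the characteristic flow in
\cite{vSW}. Its stability analysis borrows the fixed point argument of
\cite{HRS} and the Perron--Frobenius bound of \cite{AEK}. Second, we show that
the open channels lose their phase after $O(\log N)$ blocks. This is a version
of the \emph{random phase property} postulated in \cite{RS}, and it eliminates
all non-universal terms.

\subsection*{Notations and conventions}
The upper half-plane is $\HH$. For an $N\times N$ matrix $B$ we write
$\br B=N^{-1}\Tr B$, $\|B\|_2=(\Tr B^*B)^{1/2}$ and $\Im B=(B-B^*)/2\ii$, and
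$\|B\|$ is the operator norm. Scalar products are antilinear in the first
argument. We set $\kappa:=2/\beta-1\in\{0,1\}$.

We write $X\prec Y$ or $X=O_\prec(Y)$ if $\mathbf P(|X|>N^\xi Y)\le N^{-D}$ for
all $\xi,D>0$ and large $N$. This is uniform in all parameters that are not
declared fixed, in particular in the length of the wire. Events whose
complement has probability $O(N^{-D})$ for every $D$ hold \emph{with very high
probability}. The ratios $X/Y$ below have moments bounded by powers of $N$, so
such bounds carry over to moments. The constants $c,C$ and those implicit in
$\lesssim$ may depend on all fixed parameters.

\section{Main results}

\begin{assumption}\label{ass:W}
The $W_n$ are independent copies of an $N\times N$ matrix $W=W^*$ whose entries
$(w_{ab})_{a\le b}$ are independent, with $\sqrt Nw_{aa}$ distributed as
$\chi_{\rm d}$ and $\sqrt Nw_{ab}$ as $\chi_{\rm od}$ for $a<b$. These two
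fixed random variables are centred, have all moments, and
\[
 \E|\chi_{\rm od}|^2=1,\qquad
 \E\chi_{\rm od}^3=\E\chi_{\rm od}|\chi_{\rm od}|^2=0 .
\]
Either $\chi_{\rm od}$ is real ($\beta=1$), or $\E\chi_{\rm od}^2=0$
($\beta=2$).
\end{assumption}

\begin{assumption}\label{ass:E}
The numbers $\lambda>0$ and $E\in\mathbf R$ are fixed, and there is
$\sigma\in\HH$ with $|\sigma|<1$ and
\begin{equation}\label{sigma}
 E+\sigma+\frac1\sigma+\lambda^2m_*=0,\qquad m_*:=\frac{\sigma}{1-\sigma^2}.
\end{equation}
\end{assumption}

Both assumptions are in force throughout. Equation \eqref{sigma} is the Dyson
equation for the free convolution of the arcsine law with the semicircle law of
variance $\lambda^2$, which is the limiting density of states of \eqref{H}. By
\cite{Bia} a solution exists exactly when this density is positive at $E$, and
it is then unique. We define the \emph{resistivity}
\begin{equation}\label{rho}
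 \varrho:=\frac{\lambda^2|\sigma|^2}{4(\Im\sigma)^2}.
\end{equation}
For $E=0$ the solution $\sigma$ is purely imaginary, so $\varrho=\lambda^2/4$.

Let $H_L$ be the restriction of $H$ to the blocks $1,\dots,L$, and let $\Pi_n$
project onto block $n$. The leads are described by an arbitrary fixed
self-energy $\sigma_0\in\HH$. For $|E|<2$, the solution of
$\sigma_0=-1/(E+\sigma_0)$ corresponds to setting $W_n=0$ outside $[1,L]$. The
transmission matrix is the $N\times N$ block
\begin{equation}\label{t}
 t:=2\Im\sigma_0\,\bigl[(H_L-E-\sigma_0\Pi_1-\sigma_0\Pi_L)^{-1}\bigr]_{L,1}.
\end{equation}
Let $T_1\ge\dots\ge T_N$ be the eigenvalues of $t^*t$. We set
$p_k:=\sum_iT_i^k$ and $g:=p_1$.

\begin{theorem}[Ohm's law]\label{thm:ohm}
There is a bounded sequence $(b_L)$, depending only on $\lambda,E,\sigma_0$,
such that for any fixed $\epsilon>0$
\[
 \Bigl|g-\frac{N}{\varrho L+b_L}\Bigr|\prec1,\qquad 1\le L\le N^{1-\epsilon}.
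\]
\end{theorem}

The term $b_L$ is the contact resistance. Next we recall the geometric form of
the DMPK diffusion \cite{Huf,Bee}. Consider the ball of complex $N\times N$
matrices with $\|Z\|<1$, restricted to symmetric matrices if $\beta=1$. Let
\begin{equation}\label{Z}
 \dd Z=(1-ZZ^*)^{1/2}\,\dd\Xi\,(1-Z^*Z)^{1/2},\qquad Z_0=0,
\end{equation}
where $\Xi$ is a complex matrix Brownian motion with
\begin{equation}\label{Xi}
 \dd\Xi_{ab}\,\dd\overline{\Xi_{cd}}
 =(\delta_{ac}\delta_{bd}+\kappa\,\delta_{ad}\delta_{bc})\,\dd s,
 \qquad \dd\Xi_{ab}\,\dd\Xi_{cd}=0 .
\end{equation}
This is the Brownian motion of the Bergman metric. It stays in the ball, and
its generator is invariant under all biholomorphic automorphisms of the ball.
The eigenvalues $T^{\rm D}_i(s)$ of $1-Z_s^*Z_s$ form the DMPK diffusion, with
generator
\begin{equation}\label{gen}
 \cL=\sum_i\Bigl[\frac2\beta T_i^2(1-T_i)\partial_i^2
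 +T_i\Bigl(-\frac2\beta T_i+2\sum_{l\ne i}\frac{T_l(1-T_i)}{T_i-T_l}\Bigr)
 \partial_i\Bigr].
\end{equation}

\begin{theorem}[DMPK law]\label{thm:dmpk}
For every fixed $k$ there is $C=C(k)$ with the following property. Let $K\ge1$
and $f=F(p_1,\dots,p_k)$, where $F$ is smooth, vanishes for $p_1\ge K$, and is
bounded by one together with its derivatives up to order five. Then
\[
 \bigl|\E f(T)-\E f\bigl(T^{\rm D}(\varrho L/N)\bigr)\bigr|\prec K^CN^{-1/4},
 \qquad 1\le L\le KN .
\]
\end{theorem}

Thus, throughout the crossover $L\sim N$ from conductor to insulator, the law
of the transmission eigenvalues depends on the model only through $\beta$ and
$\varrho L/N$. In Appendix~\ref{app} we deduce the following.

\begin{corollary}[Universal conductance fluctuations]\label{cor:ucf}
There is $\delta>0$ such that, if $N\to\infty$ with $L\ge N^{1-\delta}$ and
$L/N\to0$, then
\[
 g-\frac N{\varrho L}\ \Rightarrow\
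 \mathcal N\Bigl(-\frac\kappa3,\ \frac{2}{15\beta}\Bigr),
 \qquad
 \frac1g\sum_iT_i(1-T_i)\to\frac13\quad\text{in probability}.
\]
\end{corollary}

The shift $-1/3$ for $\beta=1$ is the weak localization correction, and the
second limit is the Fano factor of the shot noise \cite{Bee}. The corollary
also shows that the error in Theorem~\ref{thm:ohm} cannot be reduced to $o(1)$.

Finally, let $\pm\gamma_1,\dots,\pm\gamma_N$, with
$0\le\gamma_1\le\dots\le\gamma_N$, be the Lyapunov exponents of the transfer
matrices
$\bigl(\begin{smallmatrix}E-\lambda W_n&-1\\1&0\end{smallmatrix}\bigr)$.

\begin{theorem}[Localization length]\label{thm:lyap}
For any fixed $j\ge1$ and $\xi>0$,
\[
 \gamma_j=\frac{\varrho}{N}\Bigl(j-1+\frac1\beta+O(N^{-1/4+\xi})\Bigr).
\]
\end{theorem}

\begin{remark}
No regularity of the entry distribution is needed, so random signs are covered.
The proofs do use that the third moments vanish and that neighbouring blocks
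are coupled by the identity matrix. We do not treat random couplings or the
spectral edges.
\end{remark}

\section{Proof of Theorem~\ref{thm:ohm}}\label{sec:ohm}

We will repeatedly use the following consequence of the Schwarz--Pick lemma. A
holomorphic map $\Psi$ from a half-plane into a compact subset $\cK$ of that
half-plane contracts the hyperbolic metric, by a factor less than one that
depends only on $\cK$. Hence it has a unique fixed point $z_0$, and
\begin{equation}\label{fix}
 |z-z_0|\lesssim|z-\Psi(z)|,\qquad z\in\cK .
\end{equation}
Let $\mathcal S$ be the set of Stieltjes transforms
$\fm(z)=\int(x-z)^{-1}\mu(\dd x)$ of probability measures. For
$\fm\in\mathcal S$ and $\tau\in\HH$ let $\Omega_\fm(\tau)$ be the unique
solution $\omega\in\HH$ of
\begin{equation}\label{sub}
 \omega=\tau+\lambda^2\fm(\omega).
\end{equation}
The bound \eqref{fix} applies to this equation on $\{\Im\omega>\Im\tau/2\}$,
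uniformly in $\fm$. The function $\fm\circ\Omega_\fm$ is the Stieltjes
transform of an absolutely continuous probability measure \cite{Bia}.

We first consider a single block. Let $\Sigma$ be a deterministic matrix with
$\Im\Sigma>0$, symmetric if $\beta=1$. No bound on its norm is assumed. Let
$\tau$ lie in a fixed compact subset of $\HH$. Put
$\fm(z):=-\br{(E+\Sigma+z)^{-1}}$, which belongs to $\mathcal S$, and define
\begin{gather*}
 \omega:=\Omega_\fm(\tau),\qquad M:=-(E+\Sigma+\omega)^{-1},\qquad m:=\br M,
 \qquad G:=(\lambda W-E-\Sigma-\tau)^{-1},\\
 V:=\lambda W+\lambda^2m,\qquad A:=GM^{-1},\qquad \tilde A:=M^{-1}G,\qquad
 Y:=VA .
\end{gather*}
Since $G^{-1}=M^{-1}+V$, we have
\begin{equation}\label{ids}
 A=1-GV=1-MY,\quad \tilde A=1-YM,\quad G=M-MYM,\quad A^{-1}=1+MV .
\end{equation}
Clearly $\|G\|+\|M\|\lesssim1$. Hence $A^{\pm1}$, $\tilde A$ and $Y$ have norm
at most $C(1+\|W\|)^2\prec1$. Further, set
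\[
 R:=1+2\ii\Im\omega\,M,\qquad X:=\frac{Y}{2\ii\Im\omega},\qquad
 Q:=\frac{\Im\tau}{\Im\omega}A^*A .
\]
The matrix $R$ is a contraction, because
$1-RR^*=4\Im\omega\,M(\Im\Sigma)M^*$. From
$(\Im\omega-\Im\tau)A^*A=\Im(A^*VA)=\Im Y+Y^*(\Im M)Y$ and $A=1-MY$ we obtain
the flux conservation identity
\begin{equation}\label{Q}
 Q=1-RX-(RX)^*-X^*(1-R^*R)X .
\end{equation}
Finally, let
\[
 r:=\frac{\lambda^2}{4\Im\omega\Im\tau},\qquad
 q:=\frac1{1+r\br{1-R^*R}},\qquad \mathfrak d:=\max_a|M_{aa}-m| .
\]

\begin{proposition}[Rank-uniform law for one block]\label{prop:law}
For any deterministic matrix $B$,
\begin{gather}
 |\Tr BY|+|\Tr B(Q-q)|+|\Tr B(\tilde AA-\Omega_\fm'(\tau))|
 \prec\frac{\|B\|_2}{\sqrt N},\label{law}\\
 \|\E Q-q\|\prec N^{-1}.\label{EQ}
\end{gather}
For deterministic vectors $x,y,x',y'$ of norm at most one, and with
$\varepsilon:=\|y\|_\infty+N^{-1/2}$,
\begin{align}
 N\,\E\br{x,Xy}&\prec|\br{x,y}|+|\br{x,My}|+\mathfrak d+N^{-1/2},
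 \label{m1}\\
 N\,\E\br{x,Xy}\br{x',Xy'}&\prec|\br{x,y'}|+\kappa|y^ty'|+\varepsilon,
 \label{m2}\\
 N\,\E\br{x,Xy}\overline{\br{x',Xy'}}
 &=rq\bigl(\br{x,x'}\br{y',y}+\kappa\br{x,\bar y'}\br{\bar x',y}\bigr)
 +O_\prec(\varepsilon).\label{m3}
\end{align}
\end{proposition}

By \eqref{ids}, the bound \eqref{law} also holds for $A-1$, $\tilde A-1$ and
$G-M$.

The second input is the effective medium. Write $\tau(\omega):=-1/(E+\omega)$.
An \emph{orbit} of length $k$ with \emph{datum} $\fm\in\mathcal S$ and
\emph{endpoint} $\omega_k$ is a sequence $(\omega_j,m_j)_{j=0}^k$ in $\HH^2$
such that $m_0=\fm(\omega_0)$ and, with $\tau_j:=\tau(\omega_{j+1})$,
\begin{equation}\label{orbit}
 \omega_j=\tau_j+\lambda^2m_j,\qquad m_{j+1}=\tau_j+\tau_j^2m_j,
 \qquad 0\le j<k .
\end{equation}
For each datum and endpoint there is exactly one orbit. To see this, define
\[
 (\cR\fm)(\omega):=\tau+\tau^2\fm(\Omega_\fm(\tau)),\qquad\tau=\tau(\omega).
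\]
Then $\cR\fm\in\mathcal S$, since its measure is the image of that of
$\fm\circ\Omega_\fm$ under $x\mapsto-E-1/x$. By induction on $j$, the orbit
equations are equivalent to $m_j=(\cR^j\fm)(\omega_j)$ and
$\omega_j=\Omega_{\cR^j\fm}(\tau_j)$, and these determine the orbit backwards
from $\omega_k$. By \eqref{sigma} there is a constant orbit $(\omega_*,m_*)$,
with $\omega_*:=-E-1/\sigma$ and $\tau(\omega_*)=\sigma$. Note that
$\varrho=\lambda^2/(4\Im\omega_*\Im\sigma)$.

\begin{lemma}[Stability of the effective medium]\label{lem:med}
For every compact $\cK_0\subset\HH$ there are a compact $\cK\subset\HH$ and
$c>0$ such that any two orbits of length $k$ with data $\fm,\hat\fm$ and
endpoints in $\cK_0$ satisfy
\begin{gather}
 \omega_j\in\cK,\qquad|\omega_j-\omega_*|\lesssim e^{-c\min(j,k-j)},
 \label{med1}\\
 |\omega_j-\hat\omega_j|\lesssim e^{-cj}|\fm(\hat\omega_0)-\hat m_0|
 +e^{-c(k-j)}|\omega_k-\hat\omega_k|,\label{med2}
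\end{gather}
uniformly in $0\le j\le k$ and in the data.
\end{lemma}

We prove these two statements in Sections~\ref{sec:law} and \ref{sec:med}, and
combine them in Section~\ref{sec:add}.

\subsection{Proof of Proposition~\ref{prop:law}}\label{sec:law}

\emph{Concentration.} Resample the entry $w_{ab}$. Let $\Delta$ be the change
of $W$, mark the new matrices by a prime, and put
$\Delta'=\lambda\Delta-\lambda^2\Delta G'\Delta$. The resolvent identity gives
\begin{equation}\label{resample}
 A'=A-G\Delta'A,\qquad Y'=Y+\tilde A\Delta'A .
\end{equation}
Therefore $\Tr BY$ and $\Tr BQ$ change by at most three terms of size
\[
 O_\prec(N^{-1/2})(|C_{ab}|+|C_{ba}|)+O_\prec(N^{-1})(|C_{aa}|+|C_{bb}|),
\]
where the matrices $C$ do not depend on $a,b$ and satisfy
$\|C\|_2\prec\|B\|_2$. The squares of these changes sum to
$O_\prec(\|B\|_2^2/N)$. For a function $\Phi$ of independent variables, with
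$\Phi^{(i)}$ obtained by resampling the $i$-th one, we have
$\E|\Phi-\E\Phi|^p\le C_p\E(\sum_i|\Phi-\Phi^{(i)}|^2)^{p/2}$ for $p\ge2$
\cite{BBLM}. Hence
\begin{equation}\label{conc}
 |\Tr B(Y-\E Y)|+|\Tr B(Q-\E Q)|\prec N^{-1/2}\|B\|_2 .
\end{equation}
In particular $\br G-\E\br G\prec1/N$.

\emph{Cumulant expansion.} Let $\partial_{ab}$ be the derivative in $w_{ab}$,
with $w_{ba}$ treated as a separate variable. Then
$\partial_{ab}A=-\lambda Ge_ae_b^*A$ and
$\partial_{ab}Y=\lambda\tilde Ae_ae_b^*A$. We write $\partial^l$ for any
product of $l$ derivatives $\partial_{ab}$, $\partial_{ba}$. With
$\eta_a:=|(Ay)_a|$ we have $\sum_a\eta_a^2\prec1$ and
$|\partial^l(Ay)_b|\lesssim\eta_a+\eta_b$.

Let $z=z(W)$ be one of the vectors
\[
 x,\qquad BYy\ \ (0\le B\le1),\qquad \br{x',Yy'}\,x,\qquad
 \overline{\br{x',Yy'}}\,x .
\]
In each case $\|z\|\prec1$, and $|\partial^l\bar z_a|\prec\eta'_a+\eta'_b$ for
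$l\ge1$ with some $\eta'$ satisfying $\sum_a(\eta_a')^2\prec1$. In the second
case one can take $\eta'=\eta$. In the last two cases one can take
$\eta'_a=|(\tilde A^*x')_a|$, and the bound holds with an extra factor $|x_a|$.
We apply the cumulant expansion \cite{KKP} up to order four to the first term in
\[
 \E\br{z,Yy}=\lambda\sum_{ab}\E\,w_{ab}\bar z_a(Ay)_b+\lambda^2m\,\E\br{z,Ay}.
\]
Three groups of terms are $O_\prec(N^{-3/2})$.
\begin{itemize}
\item The remainder. By \eqref{resample} the derivative bounds persist when
$w_{ab}$ is varied, so it is dominated by
$N^{-5/2}\sum_{ab}(|z_a|+\eta'_a+\eta'_b)(\eta_a+\eta_b)$.
\item The third cumulants, which occur only for $a=b$.
\item The fourth cumulant terms in which $z$ is not differentiated and a factor
$G_{ab}$ or $G_{ba}$ occurs. They are bounded by
$N^{-2}\sum_{ab}|z_a|(\eta_a+\eta_b)(|G_{ab}|+|G_{ba}|)$, and we use
$\|G\|\lesssim1$ and the Schwarz inequality.
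\end{itemize}
The only other fourth cumulant term with undifferentiated $z$ is a multiple of
$N^{-2}\sum_{ab}\bar z_aG_{aa}G_{bb}^2(Ay)_a$. We arrive at
\begin{equation}\label{cum}
 \E\br{z,Yy}=\frac\lambda N\sum_{ab}\E\,(Ay)_b
 (\partial_{ba}+\kappa\partial_{ab})\bar z_a+\E\,\mathrm I+\mathrm{II}
 +O_\prec(N^{-3/2}).
\end{equation}
Here
\[
 \mathrm I=\lambda^2(m-\br G)\br{z,Ay}-\frac{\kappa\lambda^2}N\br{z,GAy}
 +\frac\vartheta N\sum_a\bar z_aG_{aa}(Ay)_a ,
\]
where the bounded random scalar $\vartheta$ collects the diagonal variance and
the fourth cumulant. The term $\mathrm{II}$ contains the contributions of these
two cumulants in which $z$ is differentiated, so that
\begin{equation}\label{II}
 |\mathrm{II}|\lesssim\E\Bigl[\frac1N\sum_a\eta_a|\partial_{aa}\bar z_a|
 +\frac1{N^2}\sum_{ab}(\eta_a+\eta_b)\max_{1\le l\le3}|\partial^l\bar z_a|
 \Bigr]\prec\frac1N .
\end{equation}

\emph{Proof of \eqref{law} and \eqref{EQ}.} The identities \eqref{ids}, the
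concentration of $\br G$ and \eqref{cum} do not use that $m$ solves its
equation. They remain true if $m$ is replaced by $\tilde m:=\E\br G$ and
$\omega$ by $\tau+\lambda^2\tilde m$. With this choice and $z=x$, \eqref{cum}
gives $\|\E Y\|\prec1/N$. By \eqref{ids} this implies
$\tilde m-\fm(\tau+\lambda^2\tilde m)\prec1/N$, and then $\tilde m-m\prec1/N$
by \eqref{fix}. We return to the true $m$. Now $\mathrm I\prec1/N$ for every
$z$, so $\|\E Y\|\prec1/N$. Together with \eqref{conc} this proves \eqref{law}
for $Y$.

Let $G_1,M_1,Y_1$ be the matrices belonging to a nearby parameter $\tau_1$.
Then
\[
 M^{-1}(G_1-M_1)M^{-1}=-(M^{-1}M_1)\,Y_1\,(M_1M^{-1}),\qquad
 \|M_1M^{-1}\|\lesssim1 .
\]
The left side is holomorphic in $\tau_1$, with derivative
$\tilde AA-\Omega_\fm'(\tau)$ at $\tau_1=\tau$. Cauchy's formula gives the
third bound in \eqref{law}.

Next take $z=BYy$ with $B=1-R^*R$. Then
$\partial_{ba}\bar z_a=\lambda\overline{(Ay)_b}(\tilde A^*B)_{aa}$. The sum
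with $\partial_{ab}$ in \eqref{cum} is $N^{-1}$ times a matrix element of a
matrix of norm $O_\prec(1)$. Since $\Tr\tilde A^*B=\Tr B+O_\prec(1)$, we get
\[
 \E\br{y,X^*BXy}=r\br B\,\E\br{y,Qy}+O_\prec(N^{-1}).
\]
Inserting this into \eqref{Q} proves \eqref{EQ}. With \eqref{conc}, the
remaining bound in \eqref{law} follows.

\emph{Proof of \eqref{m1}--\eqref{m3}.} For $z=x$ only $\mathrm I$ remains in
\eqref{cum}. In it we use \eqref{law} for $A-1$, for $GA=M\tilde AA$ and for
$G_{aa}-M_{aa}$. This gives \eqref{m1}.

For the last two choices of $z$ we now know that $\|z\|\prec N^{-1/2}$, so
$\mathrm I\prec N^{-3/2}$. Moreover $\max_a\eta_a\prec\varepsilon$, so the
extra factor $|x_a|$ improves \eqref{II} to $\varepsilon/N$. Recall that
$\tilde A=A^t$ if $\beta=1$. The first term in \eqref{cum} is $\lambda^2/N$
times the expectation of
\begin{align*}
 &\br{x,\tilde A^*x'}\br{Ay',Ay}
 +\kappa\br{x,\overline{Ay'}}\br{A\bar x',Ay}
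 &&\text{for }z=\br{x',Yy'}x,\\
 &\br{x,Ay'}\br{x',\tilde AAy}+\kappa\br{x,A\bar x'}\,y^t\tilde AAy'
 &&\text{for }z=\overline{\br{x',Yy'}}x .
\end{align*}
By \eqref{law}, the first line gives \eqref{m3} and the second gives
\eqref{m2}. \qed

\subsection{Proof of Lemma~\ref{lem:med}}\label{sec:med}

We may assume $k\ge1$ and $\omega_*\in\cK_0$. Put $s_j:=-E-\omega_j-1/m_j$.
Since $m_j$ is a value of a Stieltjes transform at $\omega_j$, we have
$\Im m_j\ge\Im\omega_j|m_j|^2$, i.e.\ $\Im s_j\ge0$. From \eqref{orbit},
\begin{equation}\label{cf}
 s_{j+1}=\frac{m_j}{1+\tau_jm_j}=\frac{-1}{E+\lambda^2m_j+s_j},\qquad
 \tau_{j-1}=\frac{-1}{E+\lambda^2m_j+\tau_j}.
\end{equation}
Let $J$ be the tridiagonal matrix on $\{0,\dots,k-1\}$ with off-diagonal
entries $1$ and diagonal entries
$-E-\lambda^2m_j-s_0\delta_{j0}-\tau_{k-1}\delta_{j,k-1}$. Let $P=J^{-1}$. By
\eqref{cf} and the Schur complement formula, $P_{jj}=m_j$ and
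$P_{j,j+1}=-m_j\tau_j$. Taking imaginary parts yields
\[
 \Im m_i\ge\sum_jF_{ij}\Im m_j,\qquad F_{ij}:=\lambda^2|P_{ij}|^2 .
\]
As $F$ is symmetric, Schur's test gives $\|F\|\le1$. Thus
$|P_{ij}|\le1/\lambda$, and $PJ=1$ then gives $|s_0P_{j0}|\lesssim1$.

\emph{Step 1.} Suppose that the second orbit satisfies $|\hat s_0|\lesssim1$
and $\Im\hat m_j\gtrsim1$ for all $j$. We claim that
\begin{equation}\label{two}
 |P_{ij}-\hat P_{ij}|\lesssim\varepsilon_j
 :=e^{-cj}\min(1,|s_0-\hat s_0|)+e^{-c(k-j)}|\omega_k-\hat\omega_k| .
\end{equation}
We use the Combes--Thomas principle: if the entries of a matrix decay
exponentially away from the diagonal and its inverse is bounded, then the
entries of the inverse decay exponentially. (Conjugate by a weak exponential
weight.) Since $\Im(-\hat J)\gtrsim1$, it gives
$|\hat P_{ij}|\lesssim e^{-c|i-j|}$.

Let $\delta_j:=m_j-\hat m_j$ and $S_{ij}:=\lambda^2P_{ij}\hat P_{ij}$. The
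diagonal of the identity $P-\hat P=P(\hat J-J)\hat P$ reads
$((1-S)\delta)_j=O(\varepsilon_j)$. We have $2|S_{ij}|\le F_{ij}+\hat F_{ij}$,
and on the diagonal
\[
 2\Re S_{jj}=F_{jj}+\hat F_{jj}-\lambda^2|m_j-\overline{\hat m_j}|^2
 \le F_{jj}+\hat F_{jj}-2c .
\]
Hence $\Re\br{x,Sx}\le(1-c)\|x\|^2$. So $(1-S)^{-1}$ is bounded and decays
exponentially, and $|\delta_j|\lesssim\varepsilon_j$ after decreasing $c$.
Inserting this into the resolvent identity proves \eqref{two}.

\emph{Step 2.} We apply \eqref{two} with the constant orbit, for which
$\hat s_0=\sigma$. It shows that
$\Im\omega_j\ge\lambda^2\Im m_j\ge\lambda^2\Im m_*/2$, except within a bounded
distance of $0$ and $k$. By \eqref{orbit} and $|m_j|\le1/\lambda$, a lower
bound on $\Im\omega_{j+1}$ gives an upper bound on $|\omega_j|$. Likewise, if
$\omega_{j+1}$ lies in a compact subset of $\HH$, then $\omega_j$ lies in
another one. Therefore all $\omega_j$ lie in a fixed compact set $\cK$. Now
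that $\tau_j$ is bounded, the formulas for $P_{jj}$ and $P_{j,j+1}$ turn
\eqref{two} into
\begin{equation}\label{two2}
 |\omega_j-\hat\omega_j|\lesssim\varepsilon_j .
\end{equation}
With the constant orbit this is \eqref{med1}.

We also have
\[
 |1+\tau_jm_j|=|m_j||E+\lambda^2m_j+s_j|\ge\lambda^2|m_j|\Im m_j\gtrsim|m_j|^3
\]
and $|1+\tau_jm_j|\ge1-C|m_j|$. Hence $|m_{j+1}|\gtrsim1$, and so
$\Im m_{j+1}\gtrsim1$. Thus \emph{every} orbit satisfies the hypothesis of
Step 1 once its initial term is removed.

\emph{Step 3.} Let
$\varepsilon:=|\fm(\hat\omega_0)-\hat m_0|+e^{-ck}|\omega_k-\hat\omega_k|$. By
\eqref{fix} we have
$|\Omega_\fm(\hat\tau_0)-\hat\omega_0|\lesssim\varepsilon$, and therefore
$|(\cR\fm)(\hat\omega_1)-\hat m_1|\lesssim\varepsilon$.

For $s\in\HH$ let $\Theta(s)$ be the initial $\omega$ of the orbit of length
$k-1$ with datum $z\mapsto-1/(E+s+z)$ and endpoint $\omega_k$. This is a
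holomorphic map $\HH\to\cK$, because the fixed points defining it depend
holomorphically on $s$. By \eqref{cf}, the function
$\mathfrak s(\omega):=-E-\omega-1/(\cR\fm)(\omega)$ maps $\HH$ to $\HH$. By
uniqueness of orbits, $\omega_1$ is the fixed point of
$\Theta\circ\mathfrak s$. From \eqref{fix} and \eqref{two2},
\[
 |\hat\omega_1-\omega_1|
 \lesssim|\hat\omega_1-\Theta(\mathfrak s(\hat\omega_1))|
 \lesssim\min(1,|\mathfrak s(\hat\omega_1)-\hat s_1|)+\varepsilon
 \lesssim\varepsilon .
\]
Consequently $|m_1-\hat m_1|+|s_1-\hat s_1|\lesssim\varepsilon$. Now
\eqref{two2}, applied from the index $1$ on, proves \eqref{med2} for $j\ge1$.
The case $j=0$ follows by applying \eqref{fix} to \eqref{sub}. \qed

\subsection{Adding the blocks one by one}\label{sec:add}

For later use we allow any initial matrix $\Sigma_0$ with $\Im\Sigma_0>0$,
symmetric if $\beta=1$ and independent of the $W_n$. All estimates are uniform
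in $\Sigma_0$. Let $\Sigma_n:=(\lambda W_n-E-\Sigma_{n-1})^{-1}$, and for
$\omega\in\HH$ define
\begin{gather*}
 M_n(\omega):=-(E+\Sigma_n+\omega)^{-1},\qquad
 R_n(\omega):=1+2\ii\Im\omega\,M_n(\omega),\\
 t_n(\omega):=2\sqrt{\Im\omega}\,M_n(\omega)\,
 \Sigma_n\cdots\Sigma_1(\Im\Sigma_0)^{1/2}.
\end{gather*}
Since $\Im\Sigma_n=\Sigma_n(\Im\Sigma_{n-1})\Sigma_n^*$, we have
$t_n(\omega)t_n(\omega)^*=1-R_n(\omega)R_n(\omega)^*$. A direct computation
shows that, up to a scalar phase,
\begin{equation}\label{change}
 t_n(\omega')=\sqrt{1-|\zeta|^2}\,(1-\zeta R_n(\omega))^{-1}t_n(\omega),
 \qquad\zeta:=\frac{\omega'-\omega}{\omega'-\bar\omega}.
\end{equation}
The phase is $1+O(|\zeta|)$. Moreover, with $\tau=\tau(\omega)$ and
$G=(\lambda W_{n+1}-E-\Sigma_n-\tau)^{-1}$,
\begin{equation}\label{next}
 M_{n+1}(\omega)=\tau+\tau^2G,\qquad M_{n+1}(\omega)\Sigma_{n+1}=\tau G .
\end{equation}
Let $\omega_{\rm out}:=-E-1/\sigma_0$. If $\Sigma_0=\sigma_0$, then by
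\eqref{next} and the Schur complement formula the matrix \eqref{t} equals
$t_L(\omega_{\rm out})$ up to a phase.

Fix a \emph{horizon} $L$ and a deterministic endpoint, by default
$\omega_{\rm out}$. Let $\mathcal F_n$ be generated by
$\Sigma_0,W_1,\dots,W_n$, with conditional expectation $\E_n$. For $n\le L$ let
$(\omega_{n,j})_{j=n}^L$ be the orbit with datum $\br{M_n(\cdot)}$ and this
endpoint. We put $\omega_n:=\omega_{n,n}$ and
$\tau_n:=\tau(\omega_{n,n+1})$. We write $M_n,R_n,t_n$ for the above matrices
at $\omega_n$, and $g_n:=\Tr t_n^*t_n$.

Conditionally on $\mathcal F_n$, Proposition~\ref{prop:law} applies to
$(W_{n+1},\Sigma_n,\tau_n)$, and its $\omega$ is $\omega_n$. We mark the
corresponding objects by the index $n$. By \eqref{next} and \eqref{med2},
\[
 |\omega_{n+1,j}-\omega_{n,j}|\lesssim e^{-c(j-n)}|\br{G_n}-m_n|,
 \qquad n<j\le L .
\]
The last factor is bounded, and it is $O_\prec(1/N)$ by \eqref{law}. Summing
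over $n$ gives
\begin{equation}\label{close}
 |\omega_{n,j}-\omega_{0,j}|\prec N^{-1},\qquad 0\le n\le j\le L .
\end{equation}
From \eqref{next} and \eqref{change} we get
\begin{equation}\label{step}
 t_{n+1}(\omega_{n,n+1})=\alpha_nA_nt_n,\qquad t_{n+1}=D_nt_n,\qquad
 D_n=(1+O_\prec(N^{-1}))\,\alpha_nA_n ,
\end{equation}
where $\alpha_n:=(\tau_n/|\tau_n|)(\Im\tau_n/\Im\omega_n)^{1/2}$ and the error
is in operator norm. Note that $|\alpha_n|^2A_n^*A_n=Q_n$.

We now use \eqref{law} with the observable $B=t_nt_n^*$, which satisfies
$\|B\|_2^2\le\min(g_n,g_n^2)$. Together with \eqref{EQ} it gives
\begin{equation}\label{gstep}
 g_{n+1}=\frac{g_n}{1+r_ng_n/N}+\mathcal M_n+O_\prec\Bigl(\frac{g_n}N\Bigr),
 \qquad\E_n\mathcal M_n=0,\quad
 |\mathcal M_n|\prec\frac{\min(\sqrt{g_n},g_n)}{\sqrt N}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ohm}]
Take $\Sigma_0=\sigma_0$, so that $g=g_L$. The orbit $(\omega_{0,j})$ and the
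ratio $N/g_0$ are deterministic and do not depend on $N$. Define $b_L$ by
\[
 \varrho L+b_L:=\frac N{g_0}+\sum_{n<L}
 \frac{\lambda^2}{4\Im\omega_{0,n}\Im\tau(\omega_{0,n+1})}.
\]
By \eqref{med1}, $b_L$ is bounded and $\varrho L+b_L\gtrsim L$. Since
$q_n\gtrsim1$, inverting \eqref{gstep} shows that resistances add:
\[
 \frac N{g_{n+1}}=\frac N{g_n}+r_n-\frac{N\mathcal M_n}{q_n^2g_n^2}
 +O_\prec\Bigl(\frac1{g_n}\Bigr).
\]
Stop the process when $N/g_n$ first exceeds $2(\varrho L+b_L)$. Until then the
martingale increments are $O_\prec(L^{3/2}/N)$, so by Burkholder's inequality
their partial sums are $O_\prec(L^2/N)$. The error terms also sum to
$O_\prec(L^2/N)$. By \eqref{close}, each $r_n$ is within $O_\prec(1/N)$ of the
corresponding summand above. As $L^2/N\le N^{-\epsilon}L$, the process is not
stopped, with very high probability. Hence
$N/g=\varrho L+b_L+O_\prec(L^2/N)$, which is the claim.
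\end{proof}

\section{Random phase property and proof of Theorems~\ref{thm:dmpk} and
\ref{thm:lyap}}

Let $e_j$ be the $j$-th elementary symmetric polynomial of the transmission
eigenvalues. We call $f$ \emph{regular} if $f=F(\log e_1,\dots,\log e_k)$ for a
fixed $k$, where the derivatives of $F$ of orders one to three are bounded. The
estimates below are linear in this bound. We write $f_n$ for $f$ evaluated on
the spectrum of $t_n^*t_n$. Let $\ell:=\lceil C_0\log N\rceil$, with $C_0$ so
large that $e^{-c\ell}\le N^{-3}$ for the finitely many rates $c$ that occur.
Both theorems will follow from the next estimate.

\begin{proposition}\label{prop:gen}
Let $f$ be regular. For all $n<L$,
\begin{equation}\label{crude}
 |\E_nf_{n+1}-f_n|\prec\frac{1+g_n}N .
\end{equation}
If $2\ell\le n<L-\ell$, then
\begin{equation}\label{fine}
 \E\Bigl[\mathbf 1(g_n\le N^{1/4})
 \Bigl(f_{n+1}-f_n-\frac\varrho N(\cL f)_n\Bigr)\Bigr]=O_\prec(N^{-5/4}).
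\end{equation}
\end{proposition}

We record two consequences of Section~\ref{sec:ohm}. First, \eqref{gstep}
implies
\begin{equation}\label{slow}
 \frac1{g_{n+1}}=\Bigl(\frac1{g_n}+\frac{r_n}N\Bigr)
 \bigl(1+O_\prec(N^{-1/2})\bigr).
\end{equation}
Second, consider two versions of the construction with horizons at least
$n+\ell$ and endpoints in a fixed compact set. Applying \eqref{med2} to their
orbits restricted to $[n,n+\ell]$, and then \eqref{change}, we see that their
matrices $t_n$ and $t_n'$ satisfy
\begin{equation}\label{local}
 t_n'=(1+O(N^{-2}))\,t_n .
\end{equation}

\subsection{Random phase property}

\begin{lemma}\label{lem:rp}
Fix $k$ and let $2\ell\le n\le L-\ell$. For each $j\le k$ there are
$\mathcal F_n$-measurable probability weights $\pi_I$ and $N\times j$
isometries $U_I$, indexed by the $j$-element subsets $I$ of $\{1,\dots,N\}$,
such that
\begin{equation}\label{frames}
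 \frac{e_j(t_n^*Bt_n)}{e_j(t_n^*t_n)}=\sum_{|I|=j}\pi_I\det(U_I^*BU_I)
\end{equation}
for every matrix $B$. On the event $g_n\le N^{1/3}$, any two columns $w,w'$ of
any of these isometries satisfy
\begin{equation}\label{rp}
 \|w\|_\infty+\kappa|w^tw'|+\mathfrak d_n\prec N^{-1/2},\qquad
 |\br{w,R_nw'}|+|\br{w,R_n^2w'}|\prec N^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $n_0=n-\ell$. By \eqref{slow} we may work on the
$\mathcal F_{n_0}$-measurable event $g_{n_0}\le N^{1/2}$. On it we have
$g_i\le2N^{1/2}$ for $n_0\le i\le n$ with very high probability, and so
$q_i=1+O(N^{-1/2})$. Let $v,v'$ belong to an orthonormal basis of left singular
vectors of $t_{n_0}$. Put $w_i:=t_it_{n_0}^{-1}v$ and
$w_i':=t_it_{n_0}^{-1}v'$, so that $w_{i+1}=D_iw_i$. By \eqref{step},
\eqref{next} and \eqref{law} with $B$ of rank one, the following hold up to
errors $O_\prec(N^{-1/2})$:
\begin{align*}
 \br{w_{i+1},w'_{i+1}}&=\br{w_i,w'_i},&
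 \kappa\,w_{i+1}^tw'_{i+1}&=\alpha_i^2\Omega'(\tau_i)\,\kappa\,w_i^tw'_i,\\
 \|w_{i+1}\|_\infty&=|\alpha_i|\,\|w_i\|_\infty,&
 \mathfrak d_{i+1}&=|\tau_i|^2\,\mathfrak d_i .
\end{align*}
By \eqref{med1} and \eqref{close}, the triple $(\omega_i,\tau_i,m_i)$ is within
$O_\prec(1/N)$ of $(\omega_*,\sigma,m_*)$. Thus $|\alpha_i|$ and $|\tau_i|$ are
close to $|\sigma|<1$. Also $|\alpha_i^2\Omega'(\tau_i)|\le1-c$, because
\eqref{sub} gives
\[
 \Re\frac1{\Omega'(\tau)}=1-\lambda^2\Re\int\frac{\mu(\dd x)}{(x-\omega)^2}
 \ge\frac{\Im\tau}{\Im\omega}+2\lambda^2(\Im m)^2 .
\]
After $\ell$ steps we obtain the first bound in \eqref{rp} for $w_n,w_n'$, as
well as
\begin{equation}\label{iso}
 \br{w_n,w_n'}=\br{v,v'}+O_\prec(N^{-1/2}).
\end{equation}

The proof of \eqref{iso} used only the first of the four relations, which is
valid up to the horizon. We may therefore repeat it with horizon $n$ and any
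endpoint $\omega'$ in a fixed compact set. By \eqref{local}, it follows that
\eqref{iso} remains true when $t_n$ is replaced by $t_n(\omega')$ in the
definition of $w_n,w_n'$. A grid argument makes this simultaneous in $\omega'$.
In view of \eqref{change}, uniformly in $|\zeta|\le1/2$,
\[
 (1-|\zeta|^2)\sum_{a,b\ge0}\bar\zeta^a\zeta^b\br{R_n^aw_n,R_n^bw'_n}
 =\br{v,v'}+O_\prec(N^{-1/2}).
\]
For $b\ge1$, the $b$-th Fourier coefficient of the left side on the circle
$|\zeta|=N^{-1/8}$ is $N^{-b/8}(\br{w_n,R_n^bw_n'}+O_\prec(N^{-1/4}))$. Taking
$b=1,2$ proves the second bound in \eqref{rp} for $w_n,w'_n$.

Finally, let $V_I$ be the matrix whose columns are the vectors $w_n$ arising
from the singular vectors with labels in $I$. Let $T_I$ be the product of the
corresponding eigenvalues of $t_{n_0}^*t_{n_0}$. Expanding in principal minors
gives $e_j(t_n^*Bt_n)=\sum_IT_I\det(V_I^*BV_I)$. Hence \eqref{frames} holds
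with $U_I:=V_I(V_I^*V_I)^{-1/2}$ and $\pi_I$ proportional to
$T_I\det V_I^*V_I$. By \eqref{iso}, this normalization preserves \eqref{rp}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gen}}

Formula \eqref{frames} also holds, for every $n$, with the $U_I$ formed from
the left singular vectors of $t_n$ itself. By \eqref{law}, \eqref{EQ} and
\eqref{step}, the entries of $U_I^*(D_n^*D_n-1)U_I$ have conditional mean and
second moment $O_\prec((1+g_n)/N)$. As $\|D_n^{\pm1}\|\prec1$, a Taylor
expansion proves \eqref{crude}.

For \eqref{fine} we work on the event $g_n\le N^{1/4}$. Let $f^-_{n+1}$ be the
value of $f$ at $t_n^*Q_nt_n$. By \eqref{step}, \eqref{change} and
\eqref{close},
\[
 t_n^*Q_nt_n=t_{n+1}^*\bigl(1+\zeta R_{n+1}+\bar\zeta R_{n+1}^*
 +O(|\zeta|^2)\bigr)t_{n+1},\qquad|\zeta|\prec N^{-1}.
\]
Lemma~\ref{lem:rp} at time $n+1$ thus gives $|f_{n+1}-f^-_{n+1}|\prec N^{-5/4}$.

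We now use the isometries of Lemma~\ref{lem:rp} at time $n$, and put
$\xi_{ww'}:=\br{w,(Q_n-1)w'}\prec N^{-1/2}$. Then
\begin{equation}\label{taylor}
 f^-_{n+1}-f_n=\Lambda(\xi)+O_\prec(N^{-3/2}).
\end{equation}
Here $\Lambda$ is a polynomial of degree two without constant term. Its
coefficients are $\mathcal F_n$-measurable, and the sum of their absolute values
is bounded. Let $u_i$ be eigenvectors of $1-R_n^*R_n$, with eigenvalues $T_i$.
By \eqref{Q},
\begin{equation}\label{xi}
 \xi_{ww'}=-\br{R_n^*w,Xw'}-\overline{\br{R_n^*w',Xw}}
 -\sum_iT_i\,\overline{\br{u_i,Xw}}\br{u_i,Xw'},\qquad X=X_n .
\end{equation}
The last sum is $O_\prec(g_n/N)$, so it can be omitted from the quadratic terms
of $\Lambda$ at the cost of $O_\prec(N^{-5/4})$. What remains involves only the
first two moments of $X$.

Recall that $M_n=(R_n-1)/(2\ii\Im\omega_n)$. By \eqref{rp}, the moments of type
\eqref{m1} and \eqref{m2} that occur are $O_\prec(N^{-5/4})$. In \eqref{m3} we
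have $\varepsilon\prec N^{-1/2}$ and $r_nq_n=\varrho+O_\prec(N^{-3/4})$, and
summation against $T_i$ multiplies the errors by at most $N^{1/4}$. So, up to
$O_\prec(N^{-5/4})$, we may compute $\E_n\Lambda(\xi)$ by replacing $X$ with the
It\^o differential $\dd\Xi$ of \eqref{Xi}, with $\dd s=\varrho/N$.

On the other hand, start \eqref{Z} at $Z=R_n^*$. By It\^o's formula,
\[
 \dd(1-Z^*Z)=-(t_nt_n^*)^{1/2}\bigl[R_n\dd\Xi+(R_n\dd\Xi)^*
 +\dd\Xi^*(1-R_n^*R_n)\dd\Xi\bigr](t_nt_n^*)^{1/2}.
\]
The bracket is $1-Q$, with $Q$ given by \eqref{Q} for $X=\dd\Xi$. Moreover,
$(t_nt_n^*)^{1/2}B(t_nt_n^*)^{1/2}$ and $t_n^*Bt_n$ have the same spectrum.
Hence the drift $(\cL f)_n\,\dd s$ of $f$ along \eqref{Z} is given by exactly
the same computation. This proves \eqref{fine}. \qed

\subsection{Proof of Theorem~\ref{thm:dmpk}}

Symmetrizing the double sum in \eqref{gen} gives
\begin{equation}\label{pk}
\begin{gathered}
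 \cL p_k=k\Bigl[\sum_{a=1}^{k-1}p_ap_{k-a}-\sum_{a=1}^kp_ap_{k+1-a}\Bigr]
 +\kappa k\bigl[(k-1)p_k-kp_{k+1}\bigr],\\
 \dd p_k\,\dd p_l=\frac{4kl}\beta(p_{k+l}-p_{k+l+1})\,\dd s .
\end{gathered}
\end{equation}
These formulas do not involve $N$. By Newton's identities and $e_j\le p_1^j$,
the functions $f$ and $\cL f$ are regular with bound $O(K^C)$, and
$|\cL^2f|\lesssim K^C$. All three vanish for $p_1\ge K$. We may assume
$K\le N^{1/5}$. By \eqref{slow}, a step starting from $g_n>2K$ contributes
nothing, with very high probability. So for $f$ and $\cL f$ the right side of
\eqref{crude} may be replaced by $K^C/N$, and the indicator in \eqref{fine} may
be dropped.

We interpolate by placing a DMPK wire to the left of the given one. Let
$\omega_{\rm in}:=-E-\bar\sigma_0$, and choose $\Sigma_0$ such that
$R_0(\omega_{\rm in})=Z_s$, with $Z$ independent of the $W_n$. For $s=0$ this
means $\Sigma_0=\sigma_0$. Let $u_f(s,n)$ be the expectation of $f$ evaluated on
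the squared singular values of $t_n(\omega_{\rm out})$. Then
$\E f(T)=u_f(0,L)$.

Given the $W_n$, the map $R_0(\omega_{\rm in})\mapsto R_n(\omega_{\rm out})$ is
a biholomorphic automorphism of the ball. Indeed, it is composed of two Cayley
transforms and the maps $\Sigma\mapsto(\lambda W_i-E-\Sigma)^{-1}$. Thus
$R_n(\omega_{\rm out})$, as a process in $s$, has the same generator as $Z$,
and
\begin{equation}\label{ds}
 \partial_su_f=u_{\cL f}.
\end{equation}

Next we vary $n$. Let $n\ge2\ell$ and $h\le\sqrt N$, and use a horizon larger
than $n+h+\ell$. Then $|u_f(s,n)-\E f_n|\prec K^C/N$: we go back $\ell$ steps
by \eqref{crude} with horizon $n$, change the horizon by \eqref{local}, and go
forward $\ell$ steps. The same holds at time $n+h$, and for $\cL f$. We now sum
\eqref{fine} over $h$ steps, and use \eqref{crude} to replace each
$\E(\cL f)_i$ by $\E(\cL f)_n$. This gives
\[
 u_f(s,n+h)-u_f(s,n)=\frac{\varrho h}Nu_{\cL f}(s,n)+O_\prec(K^CN^{-3/4}).
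\]
By \eqref{ds}, the difference $u_f(s+\varrho h/N,n)-u_f(s,n)$ has the same
expansion. Let $n_1=\min(L,2\ell)$. After $O(K\sqrt N)$ such exchanges we obtain
\[
 u_f(0,L)=u_f(s_1,n_1)+O_\prec(K^CN^{-1/4}),\qquad s_1:=\varrho(L-n_1)/N .
\]
By \eqref{crude} with horizon $n_1$, we may replace $u_f(s_1,n_1)$ by $\E f_0$.

It remains to replace the random parameter $\omega_0\in\cK$ in $f_0$ by
$\omega_{\rm in}$. Write $Z=Z_{s_1}$ and $\tilde t=t_0(\omega_{\rm in})$. By
\eqref{change}, we have $t_0^*t_0=\tilde t^*Q\tilde t$, where
$Q=(1-|\zeta|^2)(1-\bar\zeta Z^*)^{-1}(1-\zeta Z)^{-1}$ and $|\zeta|\le1-c$. If
$\Tr\tilde t^*\tilde t>N^{1/4}$, then $f$ vanishes on both $t_0^*t_0$ and
$\tilde t^*\tilde t$. Assume the contrary. The matrix $Q$ has the form
\eqref{Q} with $R=Z$ and $X=-\zeta(1-\zeta Z)^{-1}$.

By the invariance of \eqref{Z} we may write $Z=UDU'$, with $D$ diagonal and
nonnegative and $U$ an independent Haar unitary. Here $U'=U^t$ if $\beta=1$,
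and $U'$ is a further independent Haar unitary if $\beta=2$. The matrix
elements of $X$ between right and left singular vectors of $Z$ are the entries
of
\[
 U'XU=-\zeta\,U'U(1-\zeta DU'U)^{-1}.
\]
For fixed $\zeta$ and $D$ they have mean zero, by invariance under
$U\mapsto e^{\ii\phi}U$. They are also $O(1)$-Lipschitz in the unitaries with
respect to $\|\cdot\|_2$. Such functions deviate from their mean by more than
$x$ with probability at most $Ce^{-cNx^2}$ \cite{MM}. So these entries are
$O_\prec(N^{-1/2})$, simultaneously in $\zeta$ by a grid argument. Now
\eqref{xi} and \eqref{frames}, with the left singular vectors of $\tilde t$,
give
\[
 \E f_0=\E f(T^{\rm D}(s_1))+O_\prec(K^CN^{-1/2}).
\]
Replacing $s_1$ by $\varrho L/N$ costs $O(K^C\ell/N)$. \qed

\subsection{Proof of Theorem~\ref{thm:lyap}}

Take $\Sigma_0=\sigma_0$. The automorphism
$R_0(\omega_{\rm in})\mapsto R_n(\omega_{\rm out})$ is the M\"obius action of a
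matrix in $U(N,N)$. This matrix equals the product of the first $n$ transfer
matrices, up to fixed invertible factors on both sides. By its polar
decomposition \cite{Bee}, its singular values are $e^{\pm x_i}$, and the
transmission eigenvalues are $\cosh^{-2}x_i$. By \eqref{change}, replacing
$\omega_{\rm out}$ by any $\omega\in\cK$ changes the latter by bounded factors.
Hence, for fixed $N$ and uniformly in $\omega\in\cK$,
\begin{equation}\label{osel}
 \frac1n\log T_i\bigl(t_n(\omega)^*t_n(\omega)\bigr)\to-2\gamma_i
 \qquad\text{almost surely and in }L^1 .
\end{equation}
For a function $h$ of the transmission eigenvalues write
$\overline h:=\lim L^{-1}\sum_{n<L}\E h_n$. The limit $L\to\infty$ is taken at
fixed $N$, along a subsequence on which all the averages below converge.

First consider the regular function $f=\log(1+g)$, which is bounded for fixed
$N$. By \eqref{pk} and concavity, $\cL f\le-g^2/(1+g)$. If $g_n>N^{1/4}$, then
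\eqref{gstep} and concavity give $\E_nf_{n+1}-f_n\le-cg_n/N$. The increments of
$f$ have time average zero, so \eqref{fine} implies
$\overline{g^2/(1+g)}\prec N^{-1/4}$. In particular,
\begin{equation}\label{gbar}
 \overline g\prec N^{-1/8},\qquad
 \overline{g\,\mathbf 1(g>N^{1/4})}\prec N^{-1/4}.
\end{equation}

Next take $f=\log e_j$. Let $\theta_i:=T_i\partial_i\log e_j$. These numbers lie
in $[0,1]$ and sum to $j$. From \eqref{gen} one finds
\[
 \frac{\cL e_j}{e_j}=-j(j-1)-jg+(j-1-\kappa)\sum_i\theta_iT_i ,
\]
and therefore
\[
 \cL\log e_j=-j(j-1)-\frac2\beta\sum_i\theta_i^2+O(g).
\]
We average \eqref{fine} over $n$. On the event $g_n>N^{1/4}$ we use
\eqref{crude} and \eqref{gbar} instead. With \eqref{osel} we obtain
\begin{equation}\label{aj}
 a_j:=\frac{2N}\varrho(\gamma_1+\dots+\gamma_j)
 =j(j-1)+\frac2\beta\,\nu_j+O(\overline g)+O_\prec(N^{-1/4}),
\end{equation}
where $\nu_j:=\overline{\sum_i\theta_i^2}\in[0,j]$. If
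$\gamma_j<\gamma_{j+1}$, then $T_{j+1}/T_j\to0$ by \eqref{osel}, and so
$\nu_j=j$.

The simplicity of the exponents follows from \eqref{aj} itself. Let $(a_j^*)$
be any subsequential limit of $(a_j)$ as $N\to\infty$, with $a_0^*=0$, and put
$d_j:=j(j-1)+2j/\beta$. The sequence $a^*$ is convex, and
$j(j-1)\le a_j^*\le d_j$. We have $a_j^*=d_j$ at $j=0$ and wherever the second
difference of $a^*$ is positive. There are infinitely many such indices,
because $a^*$ grows superlinearly. Between two consecutive ones $a^*$ is linear
while $d$ is strictly convex, so any index in between would violate $a^*\le d$.
Hence $a^*=d$.

It follows that $0<\gamma_1<\dots<\gamma_{j+1}$ for all large $N$. Then
$\nu_i=i$ for $i\le j$, and $\overline g=0$ by \eqref{osel}. Taking differences
in \eqref{aj} completes the proof. \qed

\appendix

\section{Proof of Corollary~\ref{cor:ucf}}\label{app}

Let $s=\varrho L/N$. We apply Theorem~\ref{thm:dmpk} with $K=2/s$ to
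$\varphi(p_1-1/s,\,sp_2)$, where $\varphi\in C_c^\infty(\mathbf R^2)$. If
$\delta$ is small, the error tends to zero. It therefore suffices to prove the
claim for the DMPK diffusion at time $s$, as $s\to0$ and $Ns^2\to\infty$. We
follow the moment calculation of Mello and Stone \cite{MS}.

Put $y=1/p_1$ and $x_k=p_k/p_1\in[0,1]$. By \eqref{pk} and It\^o's formula,
with time variable $u$,
\begin{align*}
 \dd y&=\bigl(1+\kappa x_2y+O(y^2)\bigr)\dd u+\dd\mathcal M,\\
 \dd x_2&=y^{-1}\bigl(2-3x_2+O(y+y^2)\bigr)\dd u+\dd\mathcal M_2,\\
 \dd x_3&=y^{-1}\bigl(6x_2-3x_2^2-5x_3+O(y+y^2)\bigr)\dd u+\dd\mathcal M_3 .
\end{align*}
The continuous local martingales here have quadratic variations
\[
 \dd[\mathcal M]=\frac4\beta(x_2-x_3)y^3\,\dd u,\qquad
 \dd[\mathcal M_k]=O(y)\,\dd u .
\]
Initially $y=1/N$. Stopping when $y$ reaches $2s$ and using Doob's inequality,
we see that $s^{-2}\sup_{u\le s}|y_u-u|$ is tight.

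Fix $\epsilon>0$. On $[\epsilon s,s]$, in the time variable $\log u$, the pair
$(x_2,x_3)$ thus solves
\[
 \dot x_2=2-3x_2,\qquad \dot x_3=6x_2-3x_2^2-5x_3
\]
up to errors that vanish in probability. The solutions of this system converge
to $(2/3,8/15)$, uniformly over initial values in $[0,1]^2$. Letting
$\epsilon\to0$, we conclude that $(x_2,x_3)\to(2/3,8/15)$ in probability at
time $vs$, for every $v\in(0,1]$. This gives the Fano factor $1-x_2\to1/3$. It
also gives, in probability,
\[
 \frac1{s^2}\int_0^sx_2y\,\dd u\to\frac13,\qquad
 \frac{[\mathcal M]_s}{s^4}\to\frac4\beta\cdot\frac2{15}\cdot\frac14
 =\frac2{15\beta}.
\]
By the martingale central limit theorem,
$(y_s-s)/s^2\Rightarrow\mathcal N(\kappa/3,2/(15\beta))$. Since
$p_1-1/s=-(y_s-s)/(sy_s)$, the corollary follows. \qed

\end{document}
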